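\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Car}{\mathcal{C}}
\newcommand{\Jac}{\mathcal{J}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title[Frobenius kernels of Jacobians in characteristic two]{Frobenius kernels of Jacobians\\ in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

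\begin{abstract}
We determine which Cartier operators, or equivalently which Frobenius kernels of Jacobians, occur for smooth curves of genus $g$ and $2$-rank $f$ in characteristic two when $g-f\leq g/(134\log_2 g)$: all of them do. This range is optimal up to a factor of order $\log g$. The curves are towers of Artin-Schreier covers, in which the lengths of the Jordan blocks are built independently of each other, one binary digit at a time.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. By a curve we mean a smooth, connected, projective curve over $k$. It is an open problem to decide which invariants of the $p$-torsion of an abelian variety occur for the Jacobian $\Jac_X$ of a curve $X$ of a given genus $g$; see \cite{pries_torelli} for a recent survey. Here we consider this problem for the kernel of Frobenius $\Jac_X[F]$.

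Knowing $\Jac_X[F]$ amounts to knowing the \textit{Cartier operator} $\Car$ on $H^0(X,\Omega^1_X)$ up to isomorphism. That space is the direct sum of a subspace on which $\Car$ is bijective, whose dimension is the \textit{$p$-rank} $f$, and a subspace on which $\Car$ is nilpotent. The lengths of the Jordan blocks of the second summand form a partition
$$\lambda=(\lambda_1\geq\lambda_2\geq\ldots\geq\lambda_a)\quad\text{of}\quad h=g-f,$$
which we call the \textit{Cartier partition} of $X$. The number of its parts is the \textit{$a$-number}. The pair $(g,\lambda)$ carries the same information as the ranks of all powers of $\Car$, and
$$\Jac_X[F]\cong\mu_p^{f}\times W_{\lambda_1}[F]\times\ldots\times W_{\lambda_a}[F],$$
where $W_m$ is the group of Witt vectors of length $m$. The isomorphism class of $\Jac_X[p]$, the \textit{Ekedahl-Oort type} of $X$, is a finer invariant.

Every $p$-rank occurs in every genus by \cite{fabervdgeer}, while the bounds of Re \cite{re} exclude many pairs $(g,\lambda)$. Existence results for a prescribed $\lambda$ have come from two sources. One is deformation from the boundary of the moduli space. It was used by Pries in \cite{pries_large} for some types with $h\leq 3$, and it underlies the inductive result \cite{pries_current}, Theorem 6.4. This method needs a stratum of the expected codimension. It is therefore limited to codimension at most $3g-3$, whereas an $a$-number $a$ already imposes $a(a+1)/2$ conditions.

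The other source is curves with automorphisms; see for example \cite{zhou}. For $p=2$, Elkin and Pries \cite{elkinpries} found the Ekedahl-Oort types of all hyperelliptic curves, and Booher, Groen, and Kramer-Miller \cite{bgkm} found those of all double covers of ordinary curves. The Jordan blocks of these curves have length $O(\log g)$. Over a non-ordinary base, the ramification no longer determines the answer; see \cite{boohercais}, \cite{caisulmer}, and \cite{bgkm} for bounds. The closest general result is by Pries and Ulmer \cite{priesulmer}, who show that every $\mathrm{BT}_1$ group scheme is a direct factor of some $\Jac_X[p]$. There, the genus bound is exponential in the length of the group scheme, and the complementary factor cannot be prescribed.

From now on, let $p=2$. We show in Theorem \ref{thm:main} that an arbitrary partition $\lambda$ of $h\geq1$ is the Cartier partition of a curve of genus $g$ for every
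$$g\geq 134\,h\log_2(\lambda_1+1).$$
We also find the Ekedahl-Oort type of this curve. In Corollary \ref{cor:ranks}, we deduce a complete description of the possible sequences $(\rank\Car^n)_{n\geq0}$ in the range $g-f\leq g/(134\log_2g)$. Some lower bound on $g$ is needed, since the partition $(1,\ldots,1)$ does not occur for $g<2h-1$. We remove the logarithm for partitions with parts of comparable size and for most partitions of $h$ (Corollary \ref{cor:linear}), but we have not been able to remove it for all of them.

The proof has two ingredients. Proposition \ref{prop:doubling} shows that a double cover with suitable branch points turns each Jordan block of length $m$ into one of length $2m+1$ or $2m+2$, and that this choice can be made separately for each block. Such a cover uses up one special point per block. Proposition \ref{prop:pairs} provides every new block with a spare point, whose preimages serve in all later covers. Binary expansions play a different role in the construction of supersingular curves by van der Geer and van der Vlugt \cite{vdgvdv}, where they prescribe the genus.

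\section{The Cartier operator and exact differentials}

Let $X$ be a curve with function field $K$. For each point $P$, we fix a uniformizer $t_P$ and write $K_P=k((t_P))$ and $\cO_P=k[[t_P]]$. If a differential $\omega$ is regular at $P$, then $\omega(P)$ denotes the value of $\omega/\dd t_P$ at $P$.

We recall some standard facts; see \cite{serre} and \cite{stohrvoloch}. For a separating variable $x$, the Cartier operator on rational differentials is given by
$$\Car\left((z_0^2+z_1^2x)\,\dd x\right)=z_1\,\dd x.$$
It is additive, it commutes with pullback along separable maps, and its kernel consists of the exact differentials. Moreover,
\begin{equation}
\Car(z^2\omega)=z\,\Car\omega\quad\text{and}\quad(\Res_P\Car\omega)^2=\Res_P\omega.
\label{eq:cartier}
\end{equation}
The same holds over $K_P$. If $\omega$ has a pole of order at most $n$ at $P$, then $\Car\omega$ has a pole of order at most $\lceil n/2\rceil$. A pole of order exactly $2n-1$ is sent to a pole of order exactly $n$. A non-zero exact differential has even order at every point.

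Write $H_X=H^0(X,\Omega_X^1)=H_X^{ss}\oplus H_X^{nil}$, with $\Car$ bijective on the first summand and nilpotent on the second, and let $E_X\subseteq H_X$ be the kernel of $\Car$.

Given a non-zero exact differential $v=\dd z$ and a point $P$, we write
\begin{equation}
z=\xi_P^2+\varphi_P,\qquad \xi_P,\varphi_P\in K_P,
\label{eq:primitive}
\end{equation}
where $\varphi_P$ is the sum of the terms of $z$ of odd degree in $t_P$. Then $\ord_P\varphi_P=\ord_Pv+1$. If $v\in E_X$, the adele $(\xi_P)$ defines a class $\xi(v)\in H^1(X,\cO_X)$ which depends only on $v$. Any other decomposition \eqref{eq:primitive} with all $\varphi_P\in\cO_P$ gives the same class. We put $\xi(0)=0$ and
$$\langle v,\omega\rangle=\sum_P\Res_P(\xi_P\,\omega)\qquad\text{for }v\in E_X,\ \omega\in H_X.$$
This is linear in $\omega$ and additive in $v$, with $\langle c^2v,\omega\rangle=c\langle v,\omega\rangle$ for $c\in k$.

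\begin{lem}
\label{lem:pairing}
The following statements hold.
\begin{enumerate}
\item The pairing above induces a perfect pairing between $E_X$ and $H_X/\Car H_X$.
\item Let $\tau$ be a differential whose only pole is a double pole at $P$. Then $\Car\tau\in H_X$, and for $v\in E_X$ we have $\langle v,\Car\tau\rangle\neq0$ if and only if $v(P)\neq0$.
\item If all elements of $E_X$ vanish at $P$, then there is an exact differential whose only pole is a double pole at $P$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v=\dd z\in E_X$, and let $\tau$ be any differential with $\Car\tau\in H_X$. By \eqref{eq:cartier} and the residue theorem for $z\tau$,
$$\langle v,\Car\tau\rangle^2=\sum_P\Res_P(\xi_P^2\tau)=\sum_P\Res_P(\varphi_P\tau).$$
This vanishes if $\tau\in H_X$. If $v$ pairs to zero with $H_X$, then $\xi(v)=0$ by Serre duality. In that case, $z$ differs from a square by a regular function, so $v=0$. Since $E_X$ and $H_X/\Car H_X$ have the same dimension, we get (1).

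In (2), $\Car\tau$ has at most one pole, which is simple, so it is regular. The displayed sum is a non-zero multiple of $v(P)$. For (3), take $\tau$ as in (2), which exists by Riemann-Roch. By (1) and (2), we have $\Car\tau=\Car\alpha$ for some $\alpha\in H_X$, and $\tau+\alpha$ is the required differential.
\end{proof}

We say that a basis $(u_i)_{i\in I}$ of $E_X$ is \textit{adapted, with lengths} $m_i\geq1$, if there are $\omega_i\in H_X$ such that
\begin{equation}
\Car^{m_i-1}\omega_i=u_i,\qquad\langle u_i,\omega_i\rangle\neq0,\qquad\langle u_j,\omega_i\rangle=0\ \text{ for }j\neq i\text{ with }m_j\geq m_i.
\label{eq:adapted}
\end{equation}
Let $I_{m,1}$ be the unique symmetric $\mathrm{BT}_1$ group scheme of order $2^{2m}$ with $2$-rank $0$ and $a$-number $1$; see \cite{pries_guide}, Lemma 3.1.

\begin{lem}
\label{lem:adapted}
Let $(u_i)_{i\in I}$ be an adapted basis of $E_X$ with lengths $m_i$.
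\begin{enumerate}
\item The $\omega_i$ can be chosen so that $\langle u_j,\omega_i\rangle=0$ for all $j\neq i$.
\item If we add to each $u_i$ a linear combination of the $u_j$ with $m_j>m_i$, we obtain an adapted basis with the same lengths.
\item The differentials $\Car^n\omega_i$, for $i\in I$ and $0\leq n<m_i$, form a basis of $H_X^{nil}$. In particular, the Cartier partition of $X$ has parts $m_i$. If $f$ is the $2$-rank of $X$, then
$$\Jac_X[2]\cong(\Z/2\Z\oplus\mu_2)^f\oplus\bigoplus_{i\in I}I_{m_i,1}.$$
\end{enumerate}
\end{lem}

\begin{proof}
When $I$ is ordered by length, the matrix $(\langle u_j,\omega_i\rangle)$ is triangular with non-zero diagonal. Hence we get (1) by adding to $\omega_i$ a combination of the $\omega_j$ with $m_j<m_i$, all of which are killed by $\Car^{m_i-1}$. For (2), add to $\omega_i$ the appropriate combination of the $\Car^{m_j-m_i}\omega_j$. This does not change its class modulo $\Car H_X$, and the pairings in \eqref{eq:adapted} keep their values.

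By Lemma \ref{lem:pairing}, the $\omega_i$ span $H_X/\Car H_X=H_X^{nil}/\Car H_X^{nil}$, so the $\Car^n\omega_i$ span $H_X^{nil}$. They are linearly independent because the $u_i$ are.

For the last claim, we use that $H^1_{dR}(X)$ is the Dieudonn\'e module of $\Jac_X[2]$, by \cite{oda}. By \cite{moonen}, Theorem 2.8, such a polarized module is determined by its Hasse-Witt triple. In our case, the triple consists of $H^1(X,\cO_X)$, its Frobenius $F$, and the map $\Psi:\ker F\to H_X$ which sends a class to the Frobenius of any of its lifts to $H^1_{dR}(X)$. The operator $F$ is dual to $\Car$, and \eqref{eq:primitive} shows that $\Psi(\xi(v))=v$. Choose the $\omega_i$ as in (1), and decompose $H^1(X,\cO_X)$ dually to the decomposition of $H_X$ into $H_X^{ss}$ and the Jordan blocks. Then $\xi(u_i)$ lies in the summand dual to the $i$-th block, and $\Psi(\xi(u_i))=u_i$ lies in that block. So the triple is the direct sum of an ordinary triple and of triples of dimension $m_i$ with $2$-rank $0$ and $a$-number $1$.
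\end{proof}

\section{Double covers}

Let $\pi:Y\to X$ be a ramified, separable double cover, given by $y^2+y=\phi$ with $\phi\in K$. There is an adele $(\eta_P)$ such that
\begin{equation}
\phi=\eta_P^2+\eta_P+\phi_P\qquad\text{for all }P,
\label{eq:reduction}
\end{equation}
where $\phi_P=0$ if $\pi$ is unramified over $P$, and $\phi_P$ has a pole of odd order $2e_P-1$ otherwise. We put $e_P=0$ in the first case, and we write
$$D=\sum_Pe_PP\quad\text{and}\quad y_P=y+\eta_P,\quad\text{so that}\quad y_P^2+y_P=\phi_P.$$
At the point over a branch point $P$, the different exponent is $2e_P$ and $y_P$ has a pole of order $2e_P-1$; see \cite{stichtenoth}, Section 3.7. In particular,
\begin{equation}
g(Y)=2g(X)-1+\deg D.
\label{eq:genus}
\end{equation}
Over any other point $P$, there are two points. In the completion at one of them we have $y_P=0$, and in the completion at the other we have $y_P=1$.

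We identify differentials on $X$ with their pullbacks. Any differential on $Y$ can be written as
$$\omega=\alpha+y\beta=\alpha_P+y_P\beta,\qquad\alpha_P=\alpha+\eta_P\beta,$$
where $\alpha$ and $\beta=\Tr\omega$ are differentials on $X$. Since $y=y^2+\phi$, we have
\begin{equation}
\Car\omega=\Car(\alpha+\phi\beta)+y\,\Car\beta=\Car(\alpha_P+\phi_P\beta)+y_P\,\Car\beta.
\label{eq:cartier_cover}
\end{equation}
This description is the usual starting point for studying $\Car$ on Artin-Schreier covers; compare \cite{boohercais} and \cite{bgkm}.

\begin{lem}
\label{lem:local}
With the notation above, the following statements hold.
\begin{enumerate}
\item $\omega$ is regular over $P$ if and only if $\ord_P\beta\geq0$ and $\ord_P\alpha_P\geq-e_P$.
\item If $e_P\geq1$, then the pullback of a differential of order $n$ at $P$ has order $2n+2e_P$ over $P$. In particular, it vanishes there if $n\geq0$.
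\item Let $\omega$ be exact and regular over $P$. If $e_P\geq2$, then $\beta(P)=0$. If $e_P=1$ and $\beta(P)=0$, then $\omega$ vanishes over $P$.
\end{enumerate}
\end{lem}

\begin{proof}
If $e_P=0$, the expansions of $\omega$ at the two points over $P$ are $\alpha_P$ and $\alpha_P+\beta$. If $e_P\geq1$, the orders of $\alpha_P$ and $y_P\beta$ over $P$ are $2\ord_P\alpha_P+2e_P$ and $2\ord_P\beta+1$, which have different parities. This gives (1) and (2). In (3), the differential $\alpha_P+\phi_P\beta$ is exact by \eqref{eq:cartier_cover}, so it has no term of order $1-2e_P$. For $e_P\geq2$, this forces $\beta(P)=0$. For $e_P=1$ and $\beta(P)=0$, it forces $\alpha_P$ to be regular.
\end{proof}

As $H^1(X,\Omega^1_X(D))=0$, part (1) gives an exact sequence, compatible with $\Car$,
\begin{equation}
0\to H^0(X,\Omega_X^1(D))\to H_Y\overset{\Tr}{\longrightarrow}H_X\to0.
\label{eq:sequence}
\end{equation}

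We now show that well-placed branch points determine the Cartier partition of $Y$. The filtration in the proof is the monodromy filtration of a nilpotent operator, as in \cite{deligne}, Section 1.6.

\begin{prop}
\label{prop:doubling}
Let $(u_i)_{i\in I}$ be an adapted basis of $E_X$ with lengths $m_i$. Let $J$ be a finite set disjoint from $I$, and put $m_i=0$ for $i\in J$. Let $P_i$, for $i\in I\cup J$, be distinct points of $X$ such that
\begin{itemize}
\item $u_i(P_i)\neq0$ for $i\in I$;
\item $u_j(P_i)=0$ for $i\in I\cup J$ and $j\in I$ with $j\neq i$ and $m_j\geq m_i$.
\end{itemize}
For $i\in J$, let $u_i$ be an exact differential whose only pole is a double pole at $P_i$. Suppose that $e_{P_i}=\eps_i+1$ with $\eps_i\in\{1,2\}$, and that $e_P\leq1$ at all other points. Then $(u_i)_{i\in I\cup J}$ is an adapted basis of $E_Y$ with lengths
$$L_i=2m_i+\eps_i.$$
\end{prop}

\begin{proof}
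The matrix $(u_j(P_i))_{i,j\in I}$ is triangular with non-zero diagonal. After adding to each $u_j$ with $j\in I$ a combination of basis elements of greater length, we may assume that
$$u_j(P_i)=0\quad\text{for all }j\in I\text{ and all }i\neq j.$$
Since $m_j>m_i$ implies $L_j>L_i$, Lemma \ref{lem:adapted}(2) allows us to make this change on $X$ and to undo it on $Y$. Choose the $\omega_i$, for $i\in I$, as in Lemma \ref{lem:adapted}(1), and choose $\tilde\omega_i\in H_Y$ with trace $\omega_i$. For $i\in I\cup J$, choose a differential $\tau_i$ on $X$ whose only pole is at $P_i$ and has order $\eps_i+1$.

By \eqref{eq:cartier}, a differential with at most simple poles that is killed by a power of $\Car$ is regular. Hence
$$H^0(X,\Omega^1_X(D_{red}))=\Sigma\oplus H_X^{nil},$$
where $\Car$ is bijective on $\Sigma$. For each $i\in I\cup J$, consider the list of $L_i$ differentials
\begin{equation}
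\tilde\omega_i,\ldots,\Car^{m_i-1}\tilde\omega_i,\qquad\tau_i,\ldots,\Car^{\eps_i-1}\tau_i,\qquad\omega_i,\ldots,\Car^{m_i-1}\omega_i,
\label{eq:list}
\end{equation}
in which the first and the last group are empty for $i\in J$. Denote its members by $b_{i,0},\ldots,b_{i,L_i-1}$, and put $b_{i,L_i}=0$. By \eqref{eq:sequence} and Lemma \ref{lem:adapted}(3), these lists together give a basis of $H_Y/\Sigma$.

We give $b_{i,j}$ the weight $L_i-1-2j$, and let $W_n\subseteq H_Y/\Sigma$ be the span of the basis elements of weight at most $n$. In the first group of \eqref{eq:list}, the weights are at least $\eps_i+1$. In the middle group, the weight is $0$ if $\eps_i=1$, and the weights are $1$ and $-1$ if $\eps_i=2$. In the last group, they are at most $-\eps_i-1$. We claim that
\begin{equation}
\Car b_{i,j}\in k^\times b_{i,j+1}+W_{n-3}\qquad\text{if }b_{i,j}\text{ has weight }n.
\label{eq:graded}
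\end{equation}
This needs to be checked only at the ends of the first two groups.

Let $b=\Car^{m_i-1}\tilde\omega_i$, which has weight $\eps_i+1$ and trace $u_i$. By \eqref{eq:cartier_cover}, near $P=P_l$ we have $\Car b=\Car\alpha_P+\Car(\phi_Pu_i)$, and $\Car\alpha_P$ has a pole of order at most $\lceil(\eps_l+1)/2\rceil=\eps_l$. For $l\neq i$, the exact differential $u_i$ vanishes to order at least $2$ at $P_l$, so $\Car(\phi_Pu_i)$ also has a pole of order at most $\eps_l$. For $l=i$, it has a pole of order exactly $\eps_i+1$. Thus $\Car b$ is the sum of a non-zero multiple of $\tau_i$, a combination of the $\Car\tau_l$ with $\eps_l=2$, and an element of $\Sigma\oplus H_X^{nil}$. The last two terms lie in $W_{-1}$, which gives \eqref{eq:graded}.

Next, let $b=\Car^{\eps_i-1}\tau_i$, which has weight $1-\eps_i$. Its only pole is a double pole at $P_i$. By Lemma \ref{lem:pairing}(2), we have $\Car b\in H_X$, and the coefficient of $\omega_l$ in $\Car b$ is non-zero exactly when $l=i$. The elements $\Car^j\omega_l$ with $j\geq1$ lie in $W_{-4}$. This proves \eqref{eq:graded}.

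Therefore $\Car W_n\subseteq W_{n-2}$, and on the associated graded space each list is a Jordan block whose weights are symmetric about $0$. In particular, $\Car$ is nilpotent on $H_Y/\Sigma$, and we may identify this space with $H_Y^{nil}$. The kernel of $\Car$ has dimension at most $|I\cup J|$, so the linearly independent differentials $u_i$ form a basis of $E_Y$. The symmetry of the weights shows that $\Car^n$ maps the graded piece of weight $s$ onto that of weight $s-2n$ whenever $s\leq n$. Hence
$$\Car^nW_{n-1}=W_{-n-1}\qquad\text{for all }n\geq0.$$

Fix $i$ and put $n=L_i-1$. We have $u_i\in k^\times b_{i,n}+W_{-n-1}$. This is clear for $i\in I$, and for $i\in J$ it holds because $u_i$ differs from a multiple of $b_{i,n}$ by an element of $H_X$. It follows that there is
$$\omega_i'\in k^\times b_{i,0}+W_{L_i-2}\quad\text{with}\quad\Car^{L_i-1}\omega_i'=u_i.$$
The pairing on $Y$ kills $\Sigma$. To verify \eqref{eq:adapted} for the $\omega_i'$, it is now enough to show that, among the basis elements of weight at most $L_l-1$, the functional $\langle u_l,\cdot\rangle_Y$ is non-zero on $b_{l,0}$ and on no other.

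For $l\in I$, the decomposition \eqref{eq:primitive} on $X$ can be used on $Y$. This gives $\langle u_l,\omega\rangle_Y=\langle u_l,\Tr\omega\rangle_X$, and the assertion follows. For $l\in J$, the basis elements in question have weight at most $1$, so they belong to $H^0(X,\Omega_X^1(D))$. The decomposition \eqref{eq:primitive} for $u_l$ on $X$ can be used at every point of $Y$ except the point $Q$ over $P_l$. There $\varphi_{P_l}$ has a double pole and a regular differential, so $\varphi_{P_l}\in\zeta^2+\cO_Q$ for some $\zeta$ with a simple pole. As pullbacks have trace zero, we obtain
$$\langle u_l,\alpha\rangle_Y=\Res_Q(\zeta\alpha)\qquad\text{for }\alpha\in H^0(X,\Omega_X^1(D)).$$
By Lemma \ref{lem:local}(2), this is non-zero exactly when $\alpha$ has a pole of order $\eps_l+1$ at $P_l$. The only such basis element is $\tau_l=b_{l,0}$.
\end{proof}

\begin{exmp}
Let $X$ be the supersingular elliptic curve $s^2+s=x^3$, so that $E_X$ is spanned by the nowhere vanishing differential $\dd x$. The function $xs$ has a pole of order $5$ at infinity. By Proposition \ref{prop:doubling}, the genus-$4$ curve $y^2+y=xs$ has a single Jordan block, of length $2\cdot1+2$. Indeed, $\Car$ acts by
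$$y\,\dd x\mapsto s\,\dd x\mapsto x\,\dd x\mapsto\dd x\mapsto0.$$
\end{exmp}

\begin{rem}
\label{rem:spare}
For $i\in I$, the differential $u_i$ vanishes at the point of $Y$ over $P_i$, so that point cannot play the role of $P_i$ in a further cover. If $X$ has a second point with the same properties as $P_i$, we can leave it unramified, and $Y$ again has two such points. The next section produces the second point for a new block.
\end{rem}

\section{Exact differentials with one double pole}

For exact differentials $u=s^2\dd x$ and $v=r^2\dd x$, put
$$u*v=rs\,\dd x.$$
If $v=\dd z$, then $u*v=\Car(zu)$. So this product does not depend on $x$, and it commutes with separable pullback. It is the multiplication of sections of the canonical theta characteristic of \cite{stohrvoloch}. Note that $u*u=u$ and $2\ord_P(u*v)=\ord_Pu+\ord_Pv$.

First, we construct covers for which the adele $(\eta_P)$ of \eqref{eq:reduction} is known on a given space of differentials. We use the same letter for a finite set of points and for the corresponding reduced divisor.

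\begin{lem}
\label{lem:covers}
Let $B$ and $T$ be disjoint finite subsets of $X$, and let integers $e_P\geq1$ be given for $P\in B$. Let $U\subseteq H^0(X,\Omega_X^1(2T))$ be a subspace stable under $\Car$. Then there is a set $R$ of $\dim U+1$ points, avoiding $B$, $T$, and any other given finite set, and a double cover of $X$ with the following properties.
\begin{enumerate}
\item It has the given invariants $e_P$ on $B$, it has $e_P=1$ on $R$, and it is unramified elsewhere.
\item The adele $(\eta_P)$ in \eqref{eq:reduction} can be chosen so that
\begin{equation}
\sum_P\Res_P(\eta_P\,\omega)=\sum_{P\in T}\Res_P(t_P\,\omega)\qquad\text{for all }\omega\in U.
\label{eq:control}
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathbb{A}$ be the ring of adeles and let $\Lambda=\prod_{P\notin T}\cO_P\times\prod_{P\in T}t_P^2\cO_P$. The residue pairing identifies $M=\mathbb{A}/(K+\Lambda)$ with the dual of $H^0(X,\Omega_X^1(2T))$. Squaring acts on $M$, and it preserves the annihilator $U^\perp$ by \eqref{eq:cartier}. The map $\zeta\mapsto\zeta^2+\zeta$ is an \'etale endomorphism of the vector group $U^\perp$, so it is surjective.

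Choose $R$ so that the evaluations at any $\dim U$ of its points form a basis of the dual of $U$. The points can be picked one after another, since a non-zero differential has finitely many zeros. Put $\phi_P=t_P^{1-2e_P}$ on $B$, $\phi_P=c_P/t_P$ on $R$, and $\phi_P=0$ elsewhere. Let $\theta$ be the adele equal to $t_P$ on $T$ and to $0$ elsewhere. The vectors $(c_P)\in k^R$ for which $\theta+(\phi_P)$ annihilates $U$ form an affine line on which no coordinate is constant. Choose such a vector with all $c_P\neq0$.

Now take $\zeta\in U^\perp$ with $\zeta^2+\zeta=\theta+(\phi_P)$ in $M$, and let $\eta$ be an adele representing $\theta+\zeta$. It satisfies \eqref{eq:control}. Since $\theta^2\in\Lambda$, there is $\phi\in K$ with
$$\phi\in\eta^2+\eta+(\phi_P)+\Lambda.$$
By Hensel's lemma, every element of $\Lambda$ has the form $\kappa^2+\kappa$ with $\kappa\in\Lambda$. Replacing $\eta$ by $\eta+\kappa$ preserves \eqref{eq:control} and gives \eqref{eq:reduction}. The cover $y^2+y=\phi$ is as required.
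\end{proof}

For $P\in T$, let $P'$ be the point over $P$ at which $y_P=1$, and let $P''$ be the one at which $y_P=0$.

\begin{prop}
\label{prop:pairs}
Let $Y\to X$ be a cover as in Lemma \ref{lem:covers}, with all $e_P\leq3$. Suppose that for each $P\in T$ we are given an exact differential $w_P$ on $Y$ whose only pole is a double pole at $P'$. Put $\beta_P=\Tr w_P$, and suppose that $\beta_P*\beta_Q\in U$ for all $P,Q\in T$. Then
$$w_P(Q'')\neq0\quad\text{if and only if}\quad P=Q.$$
\end{prop}

\begin{proof}
Each $\beta_P$ is exact, and its only pole is a double pole at $P$. Fix $P,Q\in T$, and write $w_P=\alpha+y\beta$ with $\beta=\beta_P$. By \eqref{eq:cartier_cover}, the differential $\tau=\alpha+\phi\beta$ is exact. At any point $S$ of $X$, we have
$$\tau=\alpha_S+\phi_S\beta+\eta_S^2\beta.$$
Write $\beta_Q=\dd z$ and $z=\xi_S^2+\varphi_S$ as in \eqref{eq:primitive}. The differentials $\xi_S^2\tau$ are exact and have no residue, so the residue theorem for $z\tau$ gives
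\begin{equation}
\sum_S\Res_S\big(\varphi_S(\alpha_S+\phi_S\beta)\big)=\sum_S\Res_S(\eta_S^2\varphi_S\beta).
\label{eq:residues}
\end{equation}
We compute the terms on the left, using Lemma \ref{lem:local}.
\begin{itemize}
\item If $e_S\in\{2,3\}$, then $\beta$ and $\beta_Q$ vanish at $S$, necessarily to order at least $2$. So $\ord_S\varphi_S\geq3$, while $\alpha_S+\phi_S\beta$ has a pole of order at most $3$. The residue is zero.
\item If $e_S=1$, then $\ord_S\varphi_S\geq1$, while $\alpha_S+\phi_S\beta$ has at most a simple pole. The residue is zero.
\item If $e_S=0$, then $\phi_S=0$, and $\alpha_S$ is the expansion of $w_P$ at the point where $y_S=0$, so it is regular. The residue is zero unless $S=Q$. At $Q$, the function $\varphi_Q$ has a simple pole, and the residue is a non-zero multiple of $w_P(Q'')$.
\end{itemize}
On the right, we have $\Car(\varphi_S\beta)=\beta_P*\beta_Q$ for every $S$. By \eqref{eq:cartier} and \eqref{eq:control}, the right-hand side of \eqref{eq:residues} is the square of
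$$\sum_{S\in T}\Res_S\big(t_S\,(\beta_P*\beta_Q)\big).$$
For $P\neq Q$, the product $\beta_P*\beta_Q$ has at most simple poles, and this sum is zero. For $P=Q$, the product is $\beta_P$, and the sum is non-zero.
\end{proof}

\begin{exmp}
Let $X=\PP^1$, and let $\phi$ be a rational function with only simple poles and with simple zeros at $x_1,\ldots,x_a\in k$. On the curve $y^2+y=\phi$, the differential
$$w_i=\frac{y^2\,\dd x}{(x-x_i)^2}$$
is exact, and its only pole is a double pole at $(x_i,1)$. It vanishes at $(x_j,0)$ for $j\neq i$, but not at $(x_i,0)$. Proposition \ref{prop:pairs} reproduces this behavior over a base of any genus.
\end{exmp}

\begin{rem}
\label{rem:cost}
One can always take $U=H^0(X,\Omega_X^1(2T))$, but then $R$ has more than $g(X)$ points. Doing this repeatedly would make the genus grow much faster than the Jordan blocks. We will instead arrange that the $\beta_P$ are pulled back from a curve several steps lower in a tower, so that a smaller $U$ suffices.
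\end{rem}

\section{Curves with a given Cartier partition}

Fix a partition $\lambda=(\lambda_1\geq\ldots\geq\lambda_a)$ of $h\geq1$. For $1\leq i\leq a$, define the integer $n(i)\geq0$ by
$$2^{n(i)+1}\leq\lambda_i+1<2^{n(i)+2}.$$
For $n\geq0$, put
$$A_n=\{i:n(i)=n\},\qquad h_n=\sum_{i\in A_n}\lambda_i,\qquad\text{and}\qquad\sigma(\lambda)=\sum_{n\geq0}\sqrt{h_n}.$$
At most $\log_2(\lambda_1+1)$ of the $h_n$ are non-zero, so the Cauchy-Schwarz inequality gives
\begin{equation}
h\leq\sigma(\lambda)^2\leq h\log_2(\lambda_1+1).
\label{eq:sigma}
\end{equation}
For $0\leq r\leq n(i)+1$, let $m_i(r)=\lfloor(\lambda_i+1)/2^r\rfloor-1$. Then $m_i(n(i)+1)=0$ and $m_i(0)=\lambda_i$, and
$$m_i(r)=2m_i(r+1)+\eps_i(r)\quad\text{with}\quad\eps_i(r)\in\{1,2\}\qquad\text{for }0\leq r\leq n(i).$$
Note that $m_j(r)\geq m_i(r)$ implies $n(j)\geq n(i)$.

For each $n$ with $A_n\neq\varnothing$, fix an integer $d_n\geq1$, and let $N$ be the largest of the numbers $n+d_n+5$. Starting from $\PP^1$, we construct a tower of double covers
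$$X_0\overset{\pi_0}{\longrightarrow}X_1\overset{\pi_1}{\longrightarrow}\ldots\overset{\pi_{N-1}}{\longrightarrow}X_N=\PP^1,$$
together with some marked points. The second subscript of a marked point indicates the curve on which it lies. An index $i\in A_n$ imposes the following conditions, where $d=d_n$.

\begin{enumerate}[(i)]
\item Choose a point $S_{i,n+d+5}$ different from the other marked points. For $n+2\leq r\leq n+d+4$, the cover $\pi_r$ has $e=1$ at $S_{i,r+1}$, and $S_{i,r}$ is the point over it.
\item The cover $\pi_{n+1}$ is unramified over $S_{i,n+2}$. We put $P_{i,n+1}=S_{i,n+2}'$ and $Q_{i,n+1}=S_{i,n+2}''$.
\item For $0\leq r\leq n$, the cover $\pi_r$ has $e=\eps_i(r)+1$ at $P_{i,r+1}$ and is unramified over $Q_{i,r+1}$. We let $P_{i,r}$ and $Q_{i,r}$ be the two points over $Q_{i,r+1}$.
\end{enumerate}

Each $\pi_r$ is obtained from Lemma \ref{lem:covers}. The set $B$ consists of the branch points required by (i) and (iii), and $R$ avoids all marked points. If $r=n+1$ with $A_n\neq\varnothing$, we take $T=\{S_{i,n+2}:i\in A_n\}$ and $U=U_n$, where $U_n$ is the pullback to $X_{n+2}$ of
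$$H^0\Big(X_{n+d_n+2},\ \Omega^1\Big(2\sum_{i\in A_n}S_{i,n+d_n+2}\Big)\Big).$$
For all other $r$, we take $T=\varnothing$ and $U=0$. By Lemma \ref{lem:local}(2), a double pole at a point with $e=1$ pulls back to a double pole. So $U_n$ is contained in $H^0(X_{n+2},\Omega^1(2T))$. It is stable under $\Car$, and it contains $u*v$ whenever it contains the exact differentials $u$ and $v$. The marked points on each curve are pairwise distinct.

\begin{prop}
\label{prop:tower}
There are exact differentials $u_i$ on $X_{n(i)+1}$, for $1\leq i\leq a$, with the following properties.
\begin{itemize}
\item[$(\mathrm{a}_r)$] The pullbacks of the $u_i$ with $n(i)\geq r$ form an adapted basis of $E_{X_r}$ with lengths $m_i(r)$.
\item[$(\mathrm{b}_n)$] For $i\in A_n$, the only pole of $u_i$ is a double pole at $P_{i,n+1}$, and the trace of $u_i$ to $X_{n+2}$ lies in $U_n$. All elements of $E_{X_{n+1}}$ vanish at $P_{i,n+1}$ and $Q_{i,n+1}$. For $i,j\in A_n$, we have $u_j(Q_{i,n+1})\neq0$ if and only if $i=j$.
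\end{itemize}
\end{prop}

\begin{proof}
We use descending induction. The statement $(\mathrm{a}_N)$ is trivial, and $(\mathrm{b}_n)$ is empty when $A_n=\varnothing$. Suppose that $(\mathrm{a}_s)$ holds for $s>r$ and that $(\mathrm{b}_n)$ holds for $n\geq r$.

If $n(i)\geq r+1$, then $P_{i,r+1}$ lies over $Q_{i,n(i)+1}$ and is unramified over it. Hence $(\mathrm{b}_{n(i)})$ gives
\begin{equation}
u_i(P_{i,r+1})\neq0,\qquad u_j(P_{i,r+1})=0\ \text{ for }j\neq i\text{ with }n(j)\geq n(i).
\label{eq:triangular}
\end{equation}
Together with $(\mathrm{b}_r)$, this shows that Proposition \ref{prop:doubling} applies to $\pi_r$, with $I=\{i:n(i)\geq r+1\}$ and $J=A_r$. We obtain $(\mathrm{a}_r)$.

It remains to prove $(\mathrm{b}_n)$ for $n=r-1$. Let $i\in A_n$ and $d=d_n$. For $n+2\leq s\leq n+d+4$, the space $E_{X_s}$ is spanned by pullbacks of differentials on $X_{s+1}$ that are regular at $S_{i,s+1}$. By Lemma \ref{lem:local}(2),
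\begin{equation}
\text{all elements of }E_{X_s}\text{ vanish at }S_{i,s}.
\label{eq:basepoint}
\end{equation}
Let $j\in A_{n+1}$. The trace of $u_j$ to $X_{n+3}$ lies in $U_{n+1}$. Since $d_{n+1}\geq1$, it is the pullback of a differential on $X_{n+4}$ that is regular at $S_{i,n+4}$, so it vanishes at $S_{i,n+3}$. By Lemma \ref{lem:local}(3), $u_j$ vanishes at $S_{i,n+2}$. The space $E_{X_{n+1}}$ is spanned by these $u_j$ and by $E_{X_{n+2}}$. Therefore its elements vanish at both points over $S_{i,n+2}$. By Lemma \ref{lem:pairing}(3), there is an exact differential $u_i$ on $X_{n+1}$ whose only pole is a double pole at $P_{i,n+1}$.

We show that $\Tr u_i\in U_n$. By \eqref{eq:basepoint} and Lemma \ref{lem:pairing}(3), there is an exact differential $v$ on $X_{n+d+4}$ whose only pole is a double pole at $S_{i,n+d+4}$. Its pullback to $X_{n+2}$ lies in $U_n$, and its only pole is a double pole at $S_{i,n+2}$. Consider the points $P_{l,n+2}$ with $n(l)\geq n+2$. If $n(l)\leq n+d+1$, then $v$ is regular at the branch point $S_{l,n(l)+3}$. So it vanishes at $S_{l,n(l)+2}$, and hence at $P_{l,n+2}$. By \eqref{eq:triangular}, we can add to $v$ a combination of the $u_j$ with $n(j)\geq n+d+2$ so that it also vanishes at the points with $n(l)\geq n+d+2$, without affecting the others. These $u_j$ are regular on $X_{n+d+2}$, so the resulting exact differential $v'$ still lies in $U_n$.

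By Lemma \ref{lem:local}(3), $\Tr u_i$ also vanishes at all the points $P_{l,n+2}$. For a suitable $c\in k$, the exact differential $\Tr u_i+cv'$ is regular. It vanishes at all these points, so it is zero by \eqref{eq:triangular}. Thus $\Tr u_i\in U_n$. Finally, Proposition \ref{prop:pairs} gives the last assertion of $(\mathrm{b}_n)$.
\end{proof}

It remains to choose the integers $d_n$ and to estimate the genus.

\begin{thm}
\label{thm:main}
Let $k$ be an algebraically closed field of characteristic two, and let $\lambda=(\lambda_1\geq\ldots\geq\lambda_a)$ be a partition of $h\geq1$. For every $g\geq134\,\sigma(\lambda)^2$, and in particular for every
$$g\geq134\,h\log_2(\lambda_1+1),$$
there is a smooth curve $X$ of genus $g$ over $k$ with Cartier partition $\lambda$ and with
$$\Jac_X[2]\cong(\Z/2\Z\oplus\mu_2)^{g-h}\oplus I_{\lambda_1,1}\oplus\ldots\oplus I_{\lambda_a,1}.$$
\end{thm}

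\begin{proof}
Write $\sigma=\sigma(\lambda)$. For $A_n\neq\varnothing$, let $d_n\geq1$ be the integer with
$$\frac{\sigma}{\sqrt{h_n}}<2^{d_n}\leq\frac{2\sigma}{\sqrt{h_n}}.$$
Consider the tower above, and let $g_r$ be the genus of $X_r$. Since $R$ has $\dim U+1$ points, \eqref{eq:genus} gives
$$g_r=2g_{r+1}+\delta_r,\qquad\text{where}\qquad\delta_r=\sum_{P\in B}e_P+\dim U$$
for the data $B$ and $U$ of $\pi_r$. Hence $g_0=\sum_r2^r\delta_r$ and $g_r\leq2^{-r}g_0$. We collect the contributions of $A_n$ to this sum.
\begin{itemize}
\item The branch points in (i) contribute $(2^{n+d_n+5}-2^{n+2})|A_n|$.
\item The space $U_n$ has dimension $g_{n+d_n+2}+2|A_n|-1$ and is used for $r=n+1$. It contributes at most $2^{-d_n-1}g_0+2^{n+2}|A_n|$.
\item The branch points in (iii) contribute at most $3(2^{n+1}-1)|A_n|$.
\end{itemize}
We have $2^n|A_n|\leq(2^{n+1}-1)|A_n|\leq h_n$. Summing over the $n$ with $A_n\neq\varnothing$, we find
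$$g_0\leq3h+\sum_n2^{d_n+5}h_n+g_0\sum_n2^{-d_n-1}\leq3h+64\sigma^2+\frac{g_0}{2}.$$
By \eqref{eq:sigma}, this gives $g_0\leq134\sigma^2\leq g$.

Now construct the last cover $\pi_0$ again, adding to $B$ another $g-g_0$ unmarked points with $e=1$. The resulting curve $X$ has genus $g$. Proposition \ref{prop:doubling} allows any number of such branch points, so the statement $(\mathrm{a}_0)$ of Proposition \ref{prop:tower} holds for $X$. Thus $E_X$ has an adapted basis with lengths $\lambda_1,\ldots,\lambda_a$, and Lemma \ref{lem:adapted}(3) finishes the proof.
\end{proof}

In terms of ranks, the result reads as follows.

\begin{cor}
\label{cor:ranks}
Let $g\geq2$, and let $g=r_0\geq r_1\geq r_2\geq\ldots$ be non-negative integers with limit $f$, where
$$g-f\leq\frac{g}{134\log_2g}.$$
There is a curve of genus $g$ over $k$ with $\rank\Car^n=r_n$ for all $n$ if and only if $r_{n-1}-r_n\geq r_n-r_{n+1}$ for all $n\geq1$. Equivalently, in this range, every commutative group scheme of order $2^g$ that is killed by Frobenius and has multiplicative part $\mu_2^f$ is the Frobenius kernel of the Jacobian of a smooth curve.
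\end{cor}

\begin{proof}
The number $\rank\Car^{n-1}-\rank\Car^n$ counts the nilpotent Jordan blocks of length at least $n$, so the inequalities are necessary. Conversely, they say that the differences $r_{n-1}-r_n$ are these counts for a partition $\lambda$ of $g-f$. If $f=g$, take an ordinary curve. Otherwise $\lambda_1+1\leq g$, and Theorem \ref{thm:main} applies.
\end{proof}

The logarithm in \eqref{eq:sigma} matters only when the parts of $\lambda$ are spread over many dyadic intervals.

\begin{cor}
\label{cor:linear}
The following statements hold.
\begin{enumerate}
\item If $\lambda_1\leq2^s\lambda_a$ for an integer $s\geq0$, then $\lambda$ is the Cartier partition of a curve of genus $g$ for every $g\geq134(s+1)h$.
\item For every $\eps>0$, there is a constant $c_\eps$ with the following property. For each $h\geq1$, a proportion at least $1-\eps$ of the partitions of $h$ are Cartier partitions of curves of every genus $g\geq c_\eps h$.
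\end{enumerate}
\end{cor}

\begin{proof}
In (1), at most $s+1$ of the $h_n$ are non-zero, so $\sigma(\lambda)^2\leq(s+1)h$.

For (2), let $\mathsf{p}(h)$ be the number of partitions of $h$, with $\mathsf{p}(h)=0$ for $h<0$. The asymptotic formula of Hardy and Ramanujan \cite{hardyramanujan} gives $\mathsf{p}(h-m)/\mathsf{p}(h)\ll e^{-2cm/\sqrt h}$ for all $m\geq0$, with an absolute constant $c>0$. The sum of the parts equal to $m$, averaged over all partitions of $h$, is therefore
$$m\sum_{j\geq1}\frac{\mathsf{p}(h-jm)}{\mathsf{p}(h)}\ll\frac{m}{e^{2cm/\sqrt h}-1}\ll\sqrt h\,e^{-cm/\sqrt h}.$$
So the average of $h_n$ is $O(h\,x_ne^{-cx_n})$, where $x_n=2^n/\sqrt h$. The sum $\sum_n\sqrt{x_n}\,e^{-cx_n/2}$ is bounded independently of $h$. By concavity of the square root, the average of $\sigma(\lambda)$ is $O(\sqrt h)$. Now apply Markov's inequality and Theorem \ref{thm:main}.
\end{proof}

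\begin{rem}
The Ekedahl-Oort stratum in Theorem \ref{thm:main} has codimension at least $a(a+1)/2$ in the moduli space of principally polarized abelian varieties. For example, for fixed $m$, the partition with $a$ parts equal to $m$ occurs in genus $g=134\,am$. The codimension then grows like $g^2$, while the moduli space of curves has dimension $3g-3$.
\end{rem}

\begin{rem}
Let $\gamma(h)$ be the least integer such that every partition of $h$ is a Cartier partition in every genus $g\geq\gamma(h)$. A differential $s^2\dd x$ is regular exactly when $s$ is a section of the divisor $\frac12\mathrm{div}(\dd x)$, which has degree $g-1$. So Clifford's theorem gives the known bound $a\leq(g+1)/2$; see \cite{stohrvoloch} and \cite{re}. Applying it to $(1,\ldots,1)$ and using Theorem \ref{thm:main}, we get
$$2h-1\leq\gamma(h)\leq\lceil134\,h\log_2(h+1)\rceil.$$
We do not know whether $\gamma(h)=O(h)$. Our proof is also specific to characteristic two, where the poles of order $3$ and $5$ supply both residues modulo $p$ without creating further Jordan blocks.
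\end{rem}

\end{document}
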